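\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsthm,amsmath}

\newtheorem{introtheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem*{defn*}{Definition}

\newcommand{\CM}{{\mathcal M}}
\newcommand{\CN}{{\mathcal N}}
\newcommand{\acl}{\operatorname{acl}}
\newcommand{\Nacl}{\operatorname{acl}_{\CN}}
\newcommand{\dcl}{\operatorname{dcl}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\ind}{\mathrel{\perp\!\!\!\perp}}
\newcommand{\eps}{\epsilon}
\newcommand{\sub}{\subseteq}
\newcommand{\0}{\emptyset}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title{Structures of arbitrary dimension in o-minimal theories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
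We prove Zilber's Trichotomy for all strongly minimal structures interpretable in o-minimal ones, as conjectured by Peterzil. The case that had remained open is that of a two-dimensional universe on which no group is given.

We then drop strong minimality: an arbitrary structure interpretable in an o-minimal one interprets an infinite field if and only if it interprets a pseudoplane. In particular, the trichotomy of Hasson, Onshuus and Peterzil for one-dimensional structures holds for geometric structures of every dimension.
\end{abstract}

\maketitle

This paper determines when a structure interpretable in an o-minimal theory interprets an infinite field. Such a field is real closed, or algebraically closed of characteristic zero (\cite{PSt}, \cite{EPR}), and we give one combinatorial criterion that detects both kinds. Throughout, o-minimal structures are densely ordered and interpretations may use parameters.

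\begin{defn*}
A structure $\CN$ is \emph{interpretable} in $\CM$ if its universe $N$ and its basic relations are definable in $\CM^{eq}$. For o-minimal $\CM$ we write $\dim N$ for the o-minimal dimension of $N$. The structure $\CN$ is \emph{geometric} if its theory eliminates $\exists^\infty$ and its algebraic closure has the exchange property.
\end{defn*}

A geometric structure has a dimension of its own, and a \emph{plane curve} is a definable subset of $N^2$ of dimension one in that sense. A definable family $\{C_q:q\in Q\}$ of plane curves is \emph{almost normal} if for each $q$ only finitely many $q'$ make $C_q\cap C_{q'}$ infinite. Saturated geometric structures fall into three classes.
\begin{description}
\item[Degenerate] The algebraic closure of a nonempty set is the union of the closures of its elements.
\item[Rich] Some almost normal family has a parameter set of dimension at least two.
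\item[Linear] Neither of the above holds.
\end{description}

Hasson, Onshuus and Peterzil \cite{HOP} described the three classes when $\CN$ is definable in an o-minimal structure and $\dim N=1$. They conjectured that the description holds in every dimension, and in particular that the following is true.

\medskip
\noindent{\bf Conjecture.} {\em A rich geometric structure definable in an o-minimal structure interprets an infinite field.}
\medskip

For strongly minimal $\CN$, where rich means not locally modular, this is Peterzil's conjecture of 2005. Hasson and Onshuus \cite{HO1,HO3} treated unstable minimal types and showed that the strongly minimal case is the remaining obstacle. In that case, Castle and Hasson \cite{CH} reduced the problem to expansions of real closed fields. There $\dim N=1$ is impossible by \cite{HOP}, and $\dim N\geq3$ is impossible by a theorem of Castle \cite{Ca2}. If $\dim N=2$ and $\CN$ expands a group, the field was constructed by Eleftheriou, Hasson and Peterzil \cite{EHP}. What was left, listed as Step 3 in \cite{Ca2}, is to interpret a group when $\dim N=2$. We do this, and obtain:

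\begin{introtheorem}\label{sm}
A strongly minimal structure which is interpretable in an o-minimal one and is not locally modular interprets an algebraically closed field of characteristic zero.
\end{introtheorem}

By \cite{PS2} the field is pure. As in \cite{HOP}, \cite{EHP}, \cite{Ca1} and \cite{CHY}, the plan is to recognise tangency of curves inside $\CN$. The difficulty in dimension two is that slopes are $2\times2$ matrices. We do not construct a complex structure to control them. We show instead that if two curves have the same derivative in \emph{one} generic direction, then their parameters are dependent in $\CN$. This already forces the slopes to form a two-dimensional set which $\CN$ can see.

Our second theorem makes no assumption on $\CN$: it need not be stable or geometric. A \emph{pseudoplane} is a nonempty bipartite graph in which every vertex has infinitely many neighbours and any two distinct vertices have finitely many common neighbours. We write $K_{k,k}$ for the complete bipartite graph with $k$ vertices on each side.

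\begin{introtheorem}\label{general}
For any structure $\CN$ interpretable in an o-minimal one, the following are equivalent.
\begin{enumerate}
\item $\CN$ interprets an infinite field.
\item $\CN$ interprets a pseudoplane.
\item For some $k$, $\CN$ interprets a $K_{k,k}$-free bipartite graph whose finite subgraphs have an unbounded ratio of edges to vertices.
\end{enumerate}
\end{introtheorem}

When $\CN$ is itself o-minimal, the equivalence of (1) and (3) is in \cite{BCSTT}. Theorem \ref{general} leads to the Conjecture, and so removes the hypothesis $\dim N=1$ from the trichotomy of \cite{HOP}.

\begin{introtheorem}\label{tri}
Let $\CN$ be a saturated geometric structure interpretable in an o-minimal one. Then one of the following holds.
\begin{enumerate}
\item $\CN$ is degenerate.
\item $\CN$ is linear, and $\CN^{eq}$ contains either a strongly minimal locally modular group, or an o-minimal group-interval whose induced structure is a reduct of that of an interval in an ordered vector space.
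\item $\CN$ is rich, and it interprets a real closed field or an algebraically closed field of characteristic zero.
\end{enumerate}
\end{introtheorem}

The new clause is (3). Clause (2) follows the lines of \cite{HOP} and \cite{HO3}.

\medskip
\noindent{\bf The structure of the paper.} Section \ref{S1} studies limits and slopes of curves in a two-dimensional strongly minimal structure. In Section \ref{S2} we build a group from the slopes and deduce Theorem \ref{sm}, quoting the results listed above. Theorems \ref{general} and \ref{tri} are proved in Section \ref{S3}. Imaginary sorts of an o-minimal structure eliminate $\exists^\infty$ (Fact \ref{facts}), so the existence of an interpretable infinite field passes to elementary substructures. We therefore always take $\CM$ to be sufficiently saturated, and parameter sets to be small.

\section{Limits and slopes of plane curves}\label{S1}

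{\em In this section $\CM$ is an o-minimal expansion of a real closed field, and $\CN$ is strongly minimal, not locally modular, and definable in $\CM$ with $\dim N=2$.}

By cell decomposition we may assume $N\sub M^2$. Adding constants, we assume that the interpretation is over $\0$ and that an elementary submodel of $\CN$ is named. Then every imaginary of $\CN$ is interalgebraic with a tuple from $N$.

\subsection{Two notions of independence}

The symbols $\dim$, $\dcl$ and the words \emph{definable}, \emph{generic}, \emph{independent} refer to $\CM$ unless prefixed by $\CN$. Morley rank in $\CN$ is denoted by $\rk$. A \emph{copy} of $a$ over $E$ is a realisation of its $\CM$-type over $E$. It is an \emph{independent copy} if it is also independent from $a$ over $E$. For $E\sub M$ put $N(E)=N\cap\dcl(E)$.

For $A\sub N$ and a tuple $a$ from $N$ we have $\dim(a/A)\leq2\rk(a/A)$. Following \cite{Ca1}, call $a$ \emph{coherent} over $A$ if equality holds. Every $\CN$-type over $A$ has a coherent realisation. By additivity of $\dim$ and $\rk$, if $a$ is coherent over $A$ then so is every tuple from $\Nacl(Aa)$.

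\begin{lemma}\label{indep}
If tuples $a,b$ from $N$ are independent over $E\sub M$, then they are $\CN$-independent over $N(E)$.
\end{lemma}
\begin{proof}
Take a sequence $a=a_0,a_1,\ldots$ which is $\CM$-indiscernible and independent over $Eb$. It is then independent over $E$. Let $q$ be its global average type in $\CN$, and let $c$ be a tuple from $N$ interalgebraic with the canonical base of $q$. For large $n$, $c$ is algebraic over $a_0\ldots a_n$ and also over $a_{n+1}\ldots a_{2n+1}$. Hence $c$ lies in $N(E)$, and $q$ does not fork over $N(E)$. Finally, $a$ realises the restriction of $q$ to $N(E)b$.
\end{proof}

We use the differential calculus of \cite[Chapter 7]{vdD}. Any $a\in M^n$ lies on an $E$-definable $C^3$-manifold of dimension $\dim(a/E)$, whose germ at $a$ is unique. Let $T(a/E)\sub M^n$ be its tangent space at $a$. Enlarging $E$ can only shrink $T(a/E)$. Definable maps are $C^3$ and of constant rank near generic points, which gives:
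\begin{itemize}
\item[(T1)] The projection $T(ab/E)\to T(a/E)$ is onto, with kernel $0\times T(b/Ea)$.
\item[(T2)] If $b=g(a)$ with $g$ definable over $E$, then $T(ab/E)$ is the graph of the differential of $g$ on $T(a/E)$.
\item[(T3)] If $b,c$ are independent over $Ea$, then $T(abc/E)$ is the fibre product of $T(ab/E)$ and $T(ac/E)$ over $T(a/E)$.
\end{itemize}
For (T3), one inclusion is clear and the dimensions agree.

\subsection{A family of curves}

Since $\CN$ is not locally modular, after naming parameters there are $x,y\in N$ and $t\in N^2$ such that $x,y$ are $\CN$-interalgebraic over $t$,
\[\rk(x,y)=2,\qquad \rk(x,t)=3,\]
and $t$ is interalgebraic with the canonical base of the strong $\CN$-type of $xy$ over $t$. Fix $F\sub N^4$, definable in $\CN$ over $\0$, whose points of rank at least $3$ are exactly the realisations of the $\CN$-type of $(x,y,t)$. We may assume that \emph{all} points $(x,y,t)$ of $F$ satisfy $y\in\Nacl(x,t)$ and $\rk(t/xy)\leq1$.

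\begin{lemma}\label{family}
\begin{enumerate}
\item If $(x,y,t),(x,y,t')\in F$ have rank $3$ and $x\notin\Nacl(t,t')$, then $t'\in\Nacl(t)$.
\item If $(x,y,t),(x',y',t)\in F$ and $\rk(x,x',t)=4$, then $t\in\Nacl(x,y,x',y')$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The strong type of $xy$ over $tt'$ forks over neither $t$ nor $t'$. So its canonical base is interalgebraic with both.

(2) Otherwise $t$ has an $\CN$-conjugate $t'\notin\Nacl(x,x',t)$ over $xyx'y'$. Then $\rk(x,x',t,t')\geq5$, so one of $x,x'$ is outside $\Nacl(t,t')$. This contradicts (1).
\end{proof}

\subsection{Semicontinuity of rank}

The next theorem is the inequality in the ``weak detection of closures'' of Castle, Hasson and Ye \cite{CHY}, which goes back to \cite{Ca1}. We include a short proof, which uses their idea of counting intersections with a moving curve.

\begin{theorem}\label{limit}
Let $A\sub N$, and let $a\in N^n$ be such that each $a_i$ is generic in $N$ over $\0$. Then $\rk(a'/A)\geq\rk(a/A)$ for all $a'\in N^n$ in some neighbourhood of $a$.
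\end{theorem}
\begin{proof}
Let $U$ be a ball around $a$ whose radius is smaller than every positive element of $\dcl(Aa)$. Any $A$-definable set meeting $U$ has $a$ in its closure. We show by induction on $n$ that every such $U$ works.

Suppose that $a'\in U$ is a counterexample. By induction, $\rk(a/A)=n$, and any $n-1$ coordinates of any point of $U\cap N^n$ are $\CN$-independent over $A$. So $\rk(a'/A)=n-1$. Let $X$ be $\CN$-definable over $A$, of rank $n-1$, such that all its points of rank $n-1$ over $A$ have the same $\CN$-type as $a'$. Then $a$ lies in the closure of $X$ but not in $X$. Thus $X$ is infinite and $n\geq2$. In particular, no coordinate of a point of $X$ of rank $n-1$ lies in $\Nacl(A)$.

For $s=(s_1,\ldots,s_n)\in(N^2)^n$ put
\[I_s=\{(w,b)\in N\times X:(w,b_i,s_i)\in F\text{ for all }i\}.\]
If $(w,b)\in I_s$, then
\begin{equation}\label{count}
\rk(w,b,s/A)=\rk(b/A)+\rk(w/Ab)+\rk(s/Awb)\leq(n-1)+1+n.
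\end{equation}
When equality holds, each $(w,b_i,s_i)$ has rank $3$. For $s$ which is $\CN$-generic over $A$, equality holds and $I_s$ is finite, of a size $l$ not depending on $s$.

Choose $z\in N$ generic over $Aa$, and put $B=Aaz$. Choose $t\in(N^2)^n$ coherent of rank $n$ over $B$, with $(z,a_i,t_i)\in F$ for all $i$. Then $\rk(z,t/A)=\rk(z,a,t/A)=2n+1$. Hence $|I_t|=l$ and $z\notin\Nacl(At)$. As $(z,a_i)$ is generic over $\0$, so is $(z,t_i)$. Write $a_i=f_i(z,t_i)$ with $f_i$ definable over $\0$. Near $(z,t_i)$ the function $f_i$ is $C^1$, its graph lies in $F$, and by (T1) it is a submersion in the second variable.

\medskip
\noindent{\bf Claim.} If $(w,b)\in I_t$, then $I_s$ meets any given neighbourhood of $(w,b)$ for all $s$ sufficiently close to $t$.
\medskip

We have $\rk(w,t_i)=3$ and $w\in\Nacl(At)$, so $\rk(z,w,t_i)=4$. By Lemma \ref{family}(2), $t_i\in\Nacl(z,a_i,w,b_i)$. Hence $(w,b)$ and $t$ are $\CN$-interalgebraic over $B$, and $(w,b)$ is coherent of rank $n$ over $B$. It follows that $(w,b)$ is generic in $N\times X$ over $B$, and that $(w,b_i)$ is generic in $N^2$ over $B$. So $(z,a_i,w,b_i)$ is generic in $N^4$ over $\0$.

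Write $t_i=h_i(z,a_i,w,b_i)$ with $h_i$ definable over $\0$. By genericity, the map
\[H(\tilde a,\tilde w,\tilde b)=\bigl(h_i(z,\tilde a_i,\tilde w,\tilde b_i)\bigr)_{i\leq n}\]
is $C^1$ near $(a,w,b)$ in $N^n\times(N\times X)$. There it satisfies
\[(\tilde w,\tilde b)\in I_{H(\tilde a,\tilde w,\tilde b)}\quad\text{and}\quad \tilde a_i=f_i\bigl(z,H_i(\tilde a,\tilde w,\tilde b)\bigr).\]
Its source and target are locally manifolds of dimension $4n$. Suppose that $(\alpha,\omega,\beta)$ is in the kernel of $DH$ at $(a,w,b)$. The last identity gives $\alpha=0$. Then $(\omega,\beta,0)\in T(w,b,t/B)$ by (T2). As $(w,b)\in\dcl(Bt)$, (T1) gives $(\omega,\beta)=0$. So $H$ is a local diffeomorphism, and the Claim follows.
\medskip

Now take $b\in X\cap U$ very close to $a$, and $w$ very close to $z$ and generic over $Ab$. The $f_i$ are submersions in their second variable, so the tuples $s$ near $t$ with $f_i(w,s_i)=b_i$ for all $i$ form a manifold of dimension $2n$. Choose $s$ generic in it. Then $(w,b)\in I_s$, and equality holds in \eqref{count}.

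Since $(z,a)\notin I_t$, the Claim gives $l$ further points of $I_s$. So $s$ is not $\CN$-generic over $A$, and therefore $w\notin\Nacl(As)$. Take an $\CN$-conjugate $(w',b')$ of $(w,b)$ over $As$ with $w'\notin\Nacl(Asw)$. Then $\rk(w,b,w',b',s/A)=2n+1$. But $s\in\Nacl(w,b,w',b')$ by Lemma \ref{family}(2), and $\rk(w,b,w',b'/A)\leq2n$. This is a contradiction.
\end{proof}

\subsection{Arcs and their slopes}

\begin{defn}
An \emph{arc} is a triple $(x,y,t)\in N\times N\times N^k$ such that $(x,t)$ and $(x,y)$ are each generic over $\0$, and $x,y$ are $\CN$-interalgebraic over $t$. Write $y=f(x,t)$ with $f$ definable over $\0$. The \emph{slope} of the arc is the matrix $\sigma=D_xf(x,t)$. Put
\[V=T(\sigma/xy),\]
a linear space of $2\times2$ matrices. The arc is \emph{full} if $Vv=M^2$ for some $v\in M^2$.
\end{defn}

The space $T(xy/t)$ is the graph of $\sigma$. So $\sigma$ does not depend on the choice of $f$, and it is invertible. For a full arc, $Vv=M^2$ holds for every $v$ generic over $xyt$.

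The \emph{inverse} $(y,x,t)$ is an arc of slope $\sigma^{-1}$, with associated space $\sigma^{-1}V\sigma^{-1}$. Let $(y,z,u)$ be an arc of slope $\tau$ which is independent from $(x,y,t)$ over $y$. Then the \emph{composite} $(x,z,tu)$ is an arc of slope $\tau\sigma$, and
\[T(\tau\sigma/xz)\supseteq T(\tau\sigma/xyzu)=\tau V.\]
Hence inverses and composites of full arcs are full.

The next lemma replaces tangency in one direction by two nearby intersection points.

\begin{lemma}\label{secant}
Let $(x,y,t)$ be an arc with $t\in N^k$, and let $t'$ be a copy of $t$ over $xy$, with slope $\sigma'$ and space $V'$. Suppose that $\sigma v=\sigma'v$ and $Vv=V'v=M^2$. Let $U$ be a neighbourhood of $(t,t')$. Then for all $x_1$ sufficiently close to $x$ and all sufficiently small $\eps\neq0$ there is $(s,s')\in U$ with
\[\rk(s,s'/y,\,x_1,\,x_1+\eps v)\leq2k-3.\]
\end{lemma}
\begin{proof}
By genericity, for all $(\tilde x,s)$ near $(x,t)$ or near $(x,t')$, the point $\tilde y=f(\tilde x,s)$ lies in $N$ and satisfies
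\begin{equation}\label{near}
\tilde y\in\Nacl(\tilde x,s),\qquad\rk(s/\tilde x\tilde y)\leq k-1.
\end{equation}
Define
\[\Phi(x_1,\eps,s)=\Bigl(f(x_1,s),\ \frac{f(x_1+\eps v,s)-f(x_1,s)}{\eps}\Bigr),\]
where the quotient is $D_xf(x_1,s)v$ for $\eps=0$. Since $f$ is $C^3$, Taylor's formula shows that $\Phi$ is $C^1$ near $(x,0,t)$ and near $(x,0,t')$. Its value at both points is $(y,\sigma v)$.

Consider the differential of $\Phi$ in $s$ at $(x,0,t)$. Its first component is onto, because $y$ is generic over $x$, and has kernel $T(t/xy)$. The second component maps this kernel onto $Vv=M^2$. So the differential is onto, and the same holds at $(x,0,t')$. By the implicit function theorem, for all $(x_1,\eps,\eta)$ near $(x,0,\sigma v)$ there is $(s,s')\in U$ with
\[\Phi(x_1,\eps,s)=\Phi(x_1,\eps,s')=(y,\eta).\]

Let $\eps\neq0$, $x_2=x_1+\eps v$ and $A=\{y,x_1,x_2\}$. Choose $\eta$ generic over $A\eps$, and put $y_2=y+\eps\eta$. Then $y_2=f(x_2,s)=f(x_2,s')$ and $y_2\notin\Nacl(A)$. By \eqref{near}, both $s$ and $s'$ have rank at most $k-2$ over $Ay_2$. Thus $\rk(s,s'/A)\leq1+2(k-2)$.
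\end{proof}

We can now show that $\CN$ sees the slope of a full arc.

\begin{theorem}\label{code}
Let $(x,y,t)$ be a full arc of slope $\sigma$, and put $p=(x,y)$ and $B=N(p)$. Then $\dim(\sigma/p)=2$, and some $c\in N\cap\Nacl(Bt)$ is interdefinable with $\sigma$ over $p$.
\end{theorem}
\begin{proof}
Let $t\in N^k$. Then $\dim(t/p)=2k-2$, and $t$ is coherent of rank $k-1$ over $B$. Take $v\in M^2$ generic over $pt$. By fullness, $\dim(\sigma v/pv)=2$. Let $t'$ be an independent copy of $t$ over $(p,v,\sigma v)$, with slope $\sigma'$. Then $\sigma'v=\sigma v$, and
\begin{equation}\label{dimpair}
\dim(t,t'/pv)=(2k-2)+(2k-4)=2(2k-3).
\end{equation}

\noindent{\bf Claim.} $\rk(t,t'/B)\leq2k-3$.
\medskip

Take three copies $(t_j,t_j',v_j)$, $j=1,2,3$, of $(t,t',v)$ over $p$, independent over $p$. Let $a=(t_1,t_1',t_2,t_2',t_3,t_3')$. By Lemma \ref{indep},
\[\rk(a/B)=3\rk(t,t'/B).\]
The vectors $v_j\in M^2$ are pairwise linearly independent. After rescaling them we have $v_3=v_1+v_2$, and each triple still satisfies the hypotheses of Lemma \ref{secant}.

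For small $\eps\neq0$ consider the triangle with vertices
\[x,\qquad x'=x+\eps v_1,\qquad x''=x+\eps v_3=x'+\eps v_2.\]
Apply Lemma \ref{secant} to each of its sides, using the pair $(t_j,t_j')$ for the side of direction $v_j$. This gives tuples $a'$ arbitrarily close to $a$ with
\[\rk(a'/B)\leq\rk(x',x''/B)+3(2k-3)\leq2+3(2k-3).\]
Every coordinate of $a$ is generic over $\0$. So by Theorem \ref{limit} the same bound holds for $\rk(a/B)$. Dividing by $3$ proves the Claim.
\medskip

The Claim gives $\dim(t,t'/p)\leq2(2k-3)$. Comparing with \eqref{dimpair}, we see that equality holds and that $v$ is generic over $ptt'$. Since $(\sigma-\sigma')v=0$, it follows that $\sigma=\sigma'$. As $t,t'$ are independent over $(p,v,\sigma v)$, we get $\sigma\in\dcl(p,v,\sigma v)$. Hence $\dim(\sigma/p)=\dim(\sigma/pv)=2$.

Now $\dim(t'/pt)=2k-4=\dim(t'/p\sigma)$, so $t$ and $t'$ are independent over $p\sigma$. Put $B'=N(p\sigma)$, and let $q$ be the strong $\CN$-type of $t'$ over $B't$. By Lemma \ref{indep}, $q$ does not fork over $B'$. Also
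\[k-2\leq\rk(t'/B't)\leq\rk(t'/Bt)\leq k-2,\]
the first inequality by dimension and the last by the Claim. So $q$ does not fork over $Bt$, while it does fork over $B$.

Take a tuple from $N$ interalgebraic with the canonical base of $q$. It has a coordinate $c$ in $\Nacl(B')\cap\Nacl(Bt)$ but not in $\Nacl(B)$. Since $t$ is coherent over $B$, so is $c$, and $\dim(c/p)=2$. As $c\in\dcl(p\sigma)$, it is interdefinable with $\sigma$ over $p$.
\end{proof}

\section{Strongly minimal structures in o-minimal theories}\label{S2}

We quote the following results.

\begin{fact}\label{known}
Let $\CN$ be strongly minimal, not locally modular, and interpretable in an o-minimal structure $\CM$.
\begin{enumerate}
\item {\rm\cite[\S3]{CH}} $N$ is internal to an interval of $M$ carrying a definable real closed field. Consequently it suffices to prove Theorem \ref{sm} when $\CM$ expands a real closed field.
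\item {\rm\cite{HOP}, \cite[Theorem 1]{Ca2}} If $\CM$ expands a real closed field, then $\dim N=2$.
\item {\rm\cite{EHP}} If $\CM$ expands a real closed field, $\dim N=2$, and $\CN$ expands a group, then $\CN$ interprets an algebraically closed field.
\end{enumerate}
\end{fact}

\begin{fact}[Hrushovski's group configuration; see {\cite[Chapter 5]{Pi}}]\label{config}
Let $c_{ij}$, $0\leq i<j\leq3$, be elements of a saturated strongly minimal set, of total rank $3$ over $B$, any two having rank $2$ over $B$. Suppose that three of them have rank $2$ over $B$ exactly when their index pairs form a triangle. Then there is an interpretable strongly minimal group in finite correspondence with a cofinite subset of the given set.
\end{fact}

\begin{proof}[Proof of Theorem \ref{sm}]
By Fact \ref{known}(1),(2) we are in the setting of Section \ref{S1}.

\medskip
\noindent{\bf Step I.} There is a full arc.
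\medskip

Let $(x,y,t)$ be a coherent point of $F$ of rank $3$. It is an arc with $\dim(t/xy)=2$. Let $f,\sigma,V$ be as before. We first record that distinct curves of $F$ cannot satisfy a common differential equation along a direction.

\medskip
\noindent{\bf Claim.} Let $g$ be one of the functions $(x,f)$ or $(x,f,D_xf)$ of $(x,t)$, and let $h=g(x,t)$. Suppose that $\dim(t/h)>0$, and let $t'$ be an independent copy of $t$ over $h$. Then $D_xg(x,t)w\neq D_xg(x,t')w$ for every nonzero $w\in M^2$.
\medskip

Suppose that both sides equal $\xi$. By (T2), $(\xi,0)$ lies in both $T(h,t)$ and $T(h,t')$. By (T3), $(\xi,0,0)\in T(h,t,t')$, and projecting gives $(w,0,0)\in T(x,t,t')$. So $\dim(x/tt')>0$ by (T1). Lemma \ref{family}(1) now gives $t'\in\Nacl(t)$, contradicting $\dim(t'/ht)>0$. This proves the Claim.

Assume that our arc is not full, so that $\dim Vv\leq1$ for all $v$. If $V$ contains an invertible matrix $S$, then every nonzero vector is an eigenvector of every element of $S^{-1}V$, so $V$ is spanned by $S$. Otherwise the nonzero elements of $V$ have rank one. They have the same image, as we see by evaluating two of them at a vector outside both kernels. This leaves two cases.

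\medskip
\noindent{\bf Case 1.} $V$ is contained in the span of an invertible matrix $S$.

Let $h=(x,y,\sigma)$. Then $\dim(t/h)\geq1$. Take $t'$ as in the Claim, and put
\[Q=D_x^2f(x,t)-D_x^2f(x,t').\]
For each $w$, both $D_xg(x,t)w$ and $D_xg(x,t')w$ lie in $T(h)$, and their difference is $(0,0,Q(w,\cdot))$. So $Q(w,\cdot)\in V$ by (T1). Write $Q(w,w')=\alpha(w)Sw'$. Since $Q$ is symmetric, $\alpha(w)w'=\alpha(w')w$ for all $w,w'$, and so $\alpha=0$. Thus $Q=0$, contradicting the Claim.

\medskip
\noindent{\bf Case 2.} $V\neq0$, and its nonzero elements have a common image line $\ell$.

Let $(x',t')$ be an independent copy of $(x,t)$ over $y$, with corresponding $\sigma',V',\ell'$.

Suppose that $\ell=\ell'$. By independence, $\ell$ is definable over $y$. Choose a nonzero row vector $m$, definable over $y$, with $m\ell=0$. Then $T(m\sigma/xy)=mV=0$, so $m\sigma\in\dcl(xy)$. If $\sigma''$ is the slope of an independent copy of $t$ over $xy$, then $m(\sigma-\sigma'')=0$. So $\sigma-\sigma''$ has a nonzero kernel, contradicting the Claim for $h=(x,y)$.

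Hence $\ell\neq\ell'$. Compose $(x,y,t)$ with $(y,x',t')$. The composite has slope $\rho=(\sigma')^{-1}\sigma$. By independence $T(\sigma,\sigma'/xyx')=V\times V'$, so
\[T(\rho/xx')\supseteq T(\rho/xyx')=(\sigma')^{-1}(V+V'\rho).\]
For generic $v$ we have $Vv+V'\rho v=\ell+\ell'=M^2$. So the composite is full. {\bf End of Step I.}

\medskip
\noindent{\bf Step II.} Constructing a group.
\medskip

Choose full arcs $(x_{i-1},x_i,t_i)$, $i=1,2,3$, with $t_i\in N^k$. We take them to be alternately copies of one full arc and of its inverse, each independent from the earlier ones over $x_{i-1}$. Put $E=\{x_0,x_1,x_2,x_3\}$ and $B=N(E)$. Then $\dim(t_1,t_2,t_3/E)=3(2k-2)$. So $(t_1,t_2,t_3)$ is coherent over $B$, and the $t_i$ are independent over $E$, each being independent from $E$ over $x_{i-1}x_i$.

For $i<j$ let $\sigma_{ij}$ be the slope of the composite arc from $x_i$ to $x_j$. All these arcs are full. By Theorem \ref{code}, $\dim(\sigma_{ij}/E)\leq2$, and $\sigma_{ij}$ is interdefinable over $E$ with some
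\[c_{ij}\in N\cap\Nacl(Bt_1t_2t_3).\]
Moreover $\dim(\sigma_{01},\sigma_{12},\sigma_{23}/E)=6$.

We have $\sigma_{il}=\sigma_{jl}\sigma_{ij}$ for $i<j<l$. Three index pairs which do not form a triangle form a spanning tree on $\{0,1,2,3\}$. The corresponding slopes determine all six, so they have dimension $6$ over $E$. It follows that any two of the slopes have dimension $4$ over $E$, and so does any triangle.

Every tuple formed from the $c_{ij}$ is coherent over $B$, so its rank is half its dimension. Thus Fact \ref{config} applies, and gives a strongly minimal group $G$ in finite correspondence with a cofinite subset of $N$. {\bf End of Step II.}

\medskip
Since $\CM$ eliminates imaginaries, $G$ is definable in $\CM$. The correspondence shows that $\dim G=2$, and that the structure induced on $G$ by $\CN$ is not locally modular. Fact \ref{known}(3) now gives an algebraically closed field, which has characteristic zero by \cite{PSt}.
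\end{proof}

\section{Pseudoplanes and the Trichotomy Theorem}\label{S3}

Now let $\CN$ be any structure interpretable in an o-minimal $\CM$. We name in $\CM$ the parameters of the interpretation. In this section \emph{definable} and $\acl$ refer to $\CN^{eq}$, while $\dim$ still refers to $\CM$.

\subsection{Basic sets}

\begin{fact}\label{facts}
\begin{enumerate}
\item {\rm\cite{Ga}} Dimension extends to $\CM^{eq}$. There it is additive, definable in families, and zero exactly on finite sets. In particular $\CN^{eq}$ eliminates $\exists^\infty$.
\item {\rm\cite{On}, \cite{EO}} $\CN$ is rosy. So \th-independence, written $\ind$, is symmetric, monotone and transitive, it has the extension property, and $a\ind_Aa$ only if $a\in\acl(A)$. In stable theories it is forking independence.
\item Let $X$ be definable. If the structure induced on $X$ is stable, then $X$ is stably embedded {\rm\cite[Corollary 2.6]{OP}}. If it is unstable, then some infinite definable $Y$ in $X^{eq}$ is linearly ordered and o-minimal with all its induced structure {\rm\cite{HO1}}. Any such $Y$ is stably embedded {\rm\cite{HO2}}.
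\item {\rm(Buechler; see \cite[Chapter 2]{Pi})} A stable structure of $U$-rank one is $1$-based or has a strongly minimal definable subset which is not locally modular.
\item {\rm(\cite{PS1}, \cite{BV}; see \cite[Fact 5.10]{BCSTT})} A saturated o-minimal structure defining no real closed field is weakly locally modular. That is, for all tuples $p,t$ there is $C\ind pt$ such that $p,t$ are independent over $\acl(Cp)\cap\acl(Ct)$.
\end{enumerate}
\end{fact}

Call an infinite definable set $Y$ \emph{basic} if it is stably embedded, has \th-rank one, and its induced structure is either stable or densely ordered and o-minimal. If $Y$ is basic and defined over $A$, then for $y\in Y$ the condition $y\notin\acl(AB)$ implies $y\ind_AB$. The next lemma is essentially contained in \cite{HO1,HO3}.

\begin{lemma}\label{basic}
Every infinite definable set $X$ has a definable subset in finite correspondence with a basic set.
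\end{lemma}
\begin{proof}
Shrinking $X$, assume that all its infinite definable subsets have the same dimension. By additivity, no infinite definable family of infinite subsets of $X$ is $k$-inconsistent. So $X$ has \th-rank one. If $X$ is stable, it is basic.

Otherwise take $Y$ from Fact \ref{facts}(3), with everything defined over $A$. Choose $y\in Y\setminus\acl(A)$. It is algebraic over $A$ and a tuple from $X$. Adding an initial segment of that tuple to $A$, we get $y\in\acl(Ax)\setminus\acl(A)$ for a single $x\in X$. Then $x\in\acl(Ay)$, as $X$ has \th-rank one. So an infinite interval of $Y$ is in finite correspondence with a subset of $X$. By elimination of $\exists^\infty$ we may take this interval to be densely ordered, and it is basic.
\end{proof}

\begin{lemma}\label{linear}
Suppose that $\CN$ interprets no infinite field. Let $Y$ be basic and defined over $A$, and let $p,t$ be tuples from $Y$ which are not independent over $A$. Then there are $C\ind_Apt$ and
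\[e\in\bigl(\acl(ACp)\cap\acl(ACt)\bigr)\setminus\acl(AC).\]
\end{lemma}
\begin{proof}
If $Y$ is o-minimal, apply Fact \ref{facts}(5). If $Y$ is stable, it has $U$-rank one. By Fact \ref{facts}(4) and Theorem \ref{sm} it is $1$-based. Take $C=\0$, and take $e$ in the canonical base of the strong type of $p$ over $At$.
\end{proof}

\subsection{Free edges}

By a \emph{graph} we mean a definable bipartite graph which is $K_{k,k}$-free for some $k$. We identify it with its set of edges. If $\Gamma$ is defined over $A$, an edge $(v,w)$ is \emph{free over $A$} if
\[v\notin\acl(Aw)\quad\text{and}\quad w\notin\acl(Av).\]
Here $v$ may lie on either side. A free edge stays free over any parameters independent from it. So having a free edge does not depend on $A$.

The ends of a free edge are never independent. Indeed, suppose that $v\ind_Aw$. Take conjugates $v_1,\ldots,v_k$ of $v$ over $Aw$, independent over $Aw$. They are distinct, and $w\notin\acl(Av_1\ldots v_k)$. So they have infinitely many common neighbours, which is impossible.

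\begin{theorem}\label{free}
If some graph has a free edge, then $\CN$ interprets an infinite field.
\end{theorem}
\begin{proof}
Suppose not. Call a side of a graph \emph{labelled} if there are $A$ and an $A$-definable basic set $Y$ with the following property: for every edge $(v,w)$ with $v$ on that side, some $y\in Y\cap\acl(Av)$ satisfies $v\in\acl(Awy)$. This property passes to subgraphs.

Among the graphs with a free edge, choose $\Gamma$ of least dimension, and subject to that with as many labelled sides as possible. All parameter sets below contain the parameters for $\Gamma$ and for its labellings.

\medskip
\noindent{\bf Claim 1.} If $(v,w)\in\Gamma$ is free over $A$ and $e\in\acl(Av)\setminus\acl(A)$, then $v\in\acl(Awe)$.
\medskip

Otherwise the edge is free over $Ae$. Let $\varphi(v,e)$ be a formula over $A$ witnessing $e\in\acl(Av)$, with $\varphi(v',\cdot)$ finite for every $v'$. For each conjugate $e'$ of $e$ over $A$, the subgraph $\{(v',w')\in\Gamma:\varphi(v',e')\}$ has a free edge. So its dimension is $\dim\Gamma$. There are infinitely many such $e'$, and each edge lies in only finitely many of these subgraphs. This contradicts the additivity of dimension.

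\medskip
\noindent{\bf Claim 2.} There are $A$, a free edge $(v,w)\in\Gamma$ over $A$, and elements $y,y_1\in\acl(Av)$ of $A$-definable basic sets, with $y\notin\acl(A)$ and $y_1\notin\acl(Ay)$.
\medskip

Let $W_0$ be the vertex set. Let $W_{j+1}$ consist of the vertices in $W_j$ having infinitely many neighbours in $W_j$. These sets are definable. By induction they all contain both ends of every free edge, so they are infinite.

Put $m=\dim W_0+1$. By Lemma \ref{basic} there are $A$, $v_0\in W_m$, and an element $y\notin\acl(A)$ of an $A$-definable basic set $Y$, such that $v_0$ and $y$ are interalgebraic over $A$. Choose a path $v_0,v_1,\ldots,v_m$ with $v_j\in W_{m-j}$ and $\dim(v_{j+1}/Av_j)>0$.

If $v_j\in\acl(Av_{j+1})$, then $\dim(v_{j+1}/A)>\dim(v_j/A)$. This cannot hold for all $j<m$. Let $j$ be least such that $v_j\notin\acl(Av_{j+1})$. Then $(v,w)=(v_j,v_{j+1})$ is free over $A$. We have $j\geq1$, for otherwise $v_0\ind_Av_1$, since $v_0$ has \th-rank one. With $u=v_{j-1}$ we get
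\[y\in\acl(Au)\sub\acl(Av),\qquad v\notin\acl(Au).\]

By Claim 1, $v\in\acl(Awy)$. A formula expressing this and $y\in Y\cap\acl(Av)$ cuts out a subgraph containing $(v,w)$ in which the side of $v$ is labelled. By the choice of $\Gamma$, that side is already labelled in $\Gamma$. Applying the labelling to the edge $(v,u)$ gives $y_1\in\acl(Av)$, in a basic set, with $v\in\acl(Auy_1)$. Then $y_1\notin\acl(Au)$, so $y_1\notin\acl(Ay)$. This proves Claim 2.
\medskip

By Claim 1, $v$ is algebraic over $Awy$ and also over $Awy_1$. Hence $y$ and $y_1$ are interalgebraic over $Aw$, and $y_1\ind_Aw$. Choose a conjugate $(w^*,y^*)$ of $(w,y)$ over $Ay_1$ with $w^*\ind_{Ay_1}vw$. Then $w^*\ind_Avw$, so we may add $w^*$ to $A$. Now $y^*$ lies in the same basic set $Y$ as $y$, and it is interalgebraic with $y_1$ over $A$. The pair $p=(y,y^*)\in Y^2$ is therefore algebraic over $Av$, and its coordinates are non-algebraic and independent over $A$.

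Some $Aw$-definable subset of $Y^2$ witnesses $y^*\in\acl(Awy)$. By stable embeddedness it is definable over $At$ for a tuple $t$ from $Y$. Replacing $t$ by a conjugate over $Aw$, we may assume $t\ind_{Aw}v$. Since $y^*\in\acl(Aty)$, the tuples $p,t$ are not independent over $A$.

Take $C$ and $e$ from Lemma \ref{linear}. By extension we may assume $C\ind_Avwt$. Then $(v,w)$ is free over $AC$, and $v\ind_{ACw}t$. As $e$ is algebraic over both $ACv$ and $ACt$, it follows that $e\in\acl(ACw)$. Claim 1, applied over $AC$, gives $v\in\acl(ACwe)=\acl(ACw)$. This is a contradiction.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{general}]
Assume (1). The points and lines of the affine plane form a pseudoplane, which gives (2). The field has characteristic zero. Consider the integer points of $[1,n]\times[1,2n^2]$ and the lines $y=ax+b$ with integers $1\leq a\leq n$ and $1\leq b\leq n^2$. They form a $K_{2,2}$-free graph with $3n^3$ vertices and $n^4$ edges, which gives (3).

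By Theorem \ref{free} it remains to find a free edge, assuming (2) or (3). A definable pseudoplane is $K_{k,k}$-free for some $k$, by elimination of $\exists^\infty$. Its edge set has larger dimension than its vertex set, so an edge of maximal dimension is free.

Finally, suppose that a graph has no free edge. By compactness, for some $m$ each edge can be assigned to one of its ends so that no vertex receives more than $m$ edges. Then every finite subgraph has at most $m$ times as many edges as vertices. So the graph in (3) has a free edge.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tri}]
Suppose that $\CN$ is rich, witnessed by $\{C_q:q\in Q\}$ over $A$. By almost normality and uniform finiteness, the incidence relation $p\in C_q$ is $K_{k,k}$-free for some $k$. Take $q$ generic in $Q$ in the sense of $\CN$, and $p\in C_q\setminus\acl(Aq)$. In that sense $(p,q)$ has dimension at least $3$, so $q\notin\acl(Ap)$. Thus $(p,q)$ is free, and Theorem \ref{free} gives (3).

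Suppose that $\CN$ is linear. Since it is not degenerate, over some $A$ there is a \emph{triangle} in $N$: three non-algebraic, pairwise independent elements, each algebraic over the other two. Here independence is that of the pregeometry of $\CN$. Let $\theta(x,y,z)$ be a formula witnessing the three algebraicities. Apply Lemma \ref{basic} to the infinite set defined by $\exists^\infty y\,\exists z\,\theta$. After enlarging $A$, we get a triangle $(x,y,z)$ in which $x$ is interalgebraic with an element of a basic set $Y$.

Take a conjugate $(x^*,z^*)$ of $(x,z)$ over $Ay$ with $z^*\notin\acl(Axy)$, and add $z^*$ to $A$. The triangle is preserved, and $y$ becomes interalgebraic with $x^*$, hence with an element of $Y$. Treat $z$ in the same way. So $Y$ contains a triangle. On the other hand, $Y$ carries no two-dimensional almost normal family of plane curves, since the finite correspondence would transfer it to $N$.

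If $Y$ is o-minimal, the Trichotomy Theorem of \cite{PS1} gives the group-interval in (2). If $Y$ is stable, it is $1$-based by Fact \ref{facts}(4). By Hrushovski's theorem \cite[Chapter 5]{Pi}, the triangle then gives a connected type-definable group of $U$-rank one in $Y^{eq}$. By stability this group is an intersection of definable groups. Groups interpretable in $\CM$ satisfy the descending chain condition (\cite{EPR}, \cite{Pi2}), so it is definable. Hence it is strongly minimal and locally modular.
\end{proof}

\end{document}
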